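\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\newcommand{\CS}{\mathrm{CS}}
\DeclareMathOperator{\dist}{dist}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\title{The Conway--Sloane bound for quantization\\ in dimensions up to eight}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The best quadratic quantizers of a uniform distribution are expected to be the body-centered cubic (BCC) lattice in dimension three and the $E_8$ lattice in dimension eight. Above dimension two, the known optimality theorems compare a lattice only with other lattices or with its own small perturbations. In 1985, Conway and Sloane conjectured a lower bound valid for all configurations, which extends Fejes T\'oth's hexagon bound to every dimension. We prove their conjecture in all dimensions $d\le 8$. In particular, no configuration improves on the BCC lattice by more than $0.86\%$, or on $E_8$ by more than $0.065\%$. The proof rests on an integration by parts that carries the error through the Voronoi faces of every dimension, combined with a calibration modeled on the regular simplex.
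\end{abstract}

\section{Introduction}

The subject of this paper is the smallest mean squared distance that can be achieved between a uniformly distributed point of $\R^d$ and a discrete set of prescribed density. This number governs the asymptotic error of quadratic quantization, and it is known only for $d=1$ and $d=2$.

In low dimensions there are convincing candidates for the optimal set, so the main difficulty lies in proving lower bounds. Such a bound must account for configurations with no symmetry, whose Voronoi cells may have any size and any combinatorial type. We show that for $d\le8$ no configuration does better than a hypothetical one whose Delaunay cells are congruent regular simplices.

\subsection{Historical survey of bounds on the quantization error}

\paragraph{Asymptotic quantization.}
For a probability measure $\nu$ on $\R^d$, let $V_N(\nu)$ be the infimum of $\int\dist(x,X)^2\,d\nu(x)$ over sets $X$ with at most $N$ points. Zador's theorem \cite{Zad82}, \cite[Thm.~6.2]{GL00} states that if $\nu$ has a finite moment of some order greater than two, and its absolutely continuous part has density $\rho$, then
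\[
\lim_{N\to\infty}N^{2/d}V_N(\nu)=d\,G_d\Bigl(\int\rho^{\frac d{d+2}}\Bigr)^{\frac{d+2}d}.
\]
The constant $G_d$ depends only on the dimension. One has $G_1=1/12$, and Fejes T\'oth \cite{FT59} proved that $G_2=5/(36\sqrt3)$, the value of the hexagonal lattice.

\paragraph{Gersho's conjecture and lattice quantizers.}
Gersho \cite{Ger79} conjectured that $G_d$ is always realized by a tiling with congruent cells, and proposed the BCC lattice for $d=3$. The expected optimizers for $d=4$ and $d=8$ are $D_4$ and $E_8$ \cite{CS82,CS99}. For $d=5,6,7$, the best known configurations are not lattices \cite{AE98,AD26}.

Among lattices, the BCC lattice is optimal by the theorem of Barnes and Sloane \cite{BS83}, recently extended to other exponents in \cite{BCR26,Luo26}, and $D_4$ is optimal by a theorem of Liu \cite{Liu26}. Ayd{\i}n and Iacobelli \cite{AI26}, whose paper prompted this one, and independently Luo and Xie \cite{LX26}, proved that the BCC lattice is stable under small periodic perturbations. Choksi and Lu \cite{CL20} bounded the complexity of optimal cells in dimension three.

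\paragraph{The ball bound and the Conway--Sloane conjecture.}
Replacing each cell by a ball gives
\[
G_d\ge\frac{1}{(d+2)\,\omega_d^{2/d}},
\]
where $\omega_d$ is the volume of the unit ball \cite{Zad82}. This bound has been improved for lattices \cite{Liu26}, and for general configurations in sufficiently high dimensions \cite{Ajj20}. To our knowledge, it has remained the best explicit lower bound on $G_d$ for $3\le d\le8$.

Conway and Sloane \cite{CS85} conjectured a considerably stronger bound $G_d\ge G_d^{\CS}$, where $G_d^{\CS}$ is computed from the regular simplex as recalled below. Equality holds for $d\le2$. The conjectured bound is the usual benchmark for quantizers in low dimensions \cite[Ch.~2]{CS99}; see \cite{Ord25} for its behavior in high dimensions.

\paragraph{Comparison with related problems.}
The conjecture is the analogue for quantization of the simplex bounds of Rogers for packings \cite{Rog58} and of Coxeter, Few and Rogers for coverings \cite{CFR59}. In those problems, a pointwise constraint bounds all edge lengths from below or all circumradii from above. Quantization has no such constraint, and large and small simplices can compensate for one another. A second obstacle is that a Delaunay simplex need not contain its circumcenter. The natural dissection of the error into orthoschemes then has pieces of both signs \cite{EGMN14}, which prevents a direct use of Jensen's inequality.

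\subsection{Setting, theorem statements and outline}

\subsubsection{The regular simplex}

Let $\Delta_d$ be the regular $d$-simplex with edge length $\sqrt2$; its volume is $\sqrt{d+1}/d!$. Let $\theta_d$ be its solid angle at a vertex, as a fraction of the full angle. Put
\begin{equation}\label{eq:cs}
n_*:=\frac{(d+1)\theta_d}{|\Delta_d|},\qquad
Q_*:=\frac1{d+1}\sum_{j=1}^d\frac j{j+2},\qquad
G_d^{\CS}:=\frac1d\,n_*^{2/d}Q_* .
\end{equation}
If copies of $\Delta_d$ could tile space face to face, their vertices would have density $n_*$ and mean squared error $Q_*$. The number $G_d^{\CS}$ is the constant of \cite{CS85}, where $\theta_d$ is written as a Schl\"afli function.

\subsubsection{The lower bound}

A \emph{periodic configuration} $X\subset\R^d$ is a nonempty finite union of cosets of a full-rank lattice $\Lambda$. With $\T=\R^d/\Lambda$, we define its density, error and normalized error by
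\[
n:=\frac{\#(X/\Lambda)}{|\T|},\qquad
Q:=\frac1{|\T|}\int_\T\dist(x,X)^2\,dx,\qquad
G(X):=\frac1d\,n^{2/d}Q .
\]
Our main result is the following.

\begin{theorem}\label{thm:main}
Let $3\le d\le8$. Every periodic configuration $X\subset\R^d$ satisfies $G(X)\ge G_d^{\CS}$. Consequently, for every $N\ge1$ and all $x_1,\dots,x_N\in\R^d$,
\[
\int_{[0,1]^d}\min_i|x-x_i|^2\,dx\ \ge\ d\,G_d^{\CS}\,N^{-2/d},
\]
and the Conway--Sloane conjecture $G_d\ge G_d^{\CS}$ holds.
\end{theorem}

Table~\ref{tab:bounds} compares this bound with the best known constructions. In the three dimensions where a lattice is expected to be optimal, we obtain:

\begin{corollary}
We have $G_3\ge\frac{43}{360}\bigl(\frac9\pi\arccos\frac13-3\bigr)^{2/3}$, and
\[
G(\mathrm{BCC})\le1.0086\,G_3,\qquad G(D_4)\le1.0068\,G_4,\qquad G(E_8)\le1.00065\,G_8 .
\]
\end{corollary}

\begin{table}[ht]
\centering
\begin{tabular}{ccclr}
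\toprule
$d$ & ball bound & Theorem~\ref{thm:main} & best known configuration & gap\\
\midrule
3 & 0.07696 & 0.07787 & 0.07854\quad BCC & $0.86\%$\\
4 & 0.07502 & 0.07608 & 0.07660\quad $D_4$ & $0.68\%$\\
5 & 0.07351 & 0.07465 & 0.07561\quad \cite{AD26} & $1.29\%$\\
6 & 0.07230 & 0.07347 & 0.07423\quad \cite{AD26} & $1.04\%$\\
7 & 0.07129 & 0.07248 & 0.07273\quad $D_7^+$ \cite{AE98} & $0.35\%$\\
8 & 0.07045 & 0.07163 & 0.07168\quad $E_8$ & $0.065\%$\\
\bottomrule
\end{tabular}
\caption{Bounds on $G_d$, truncated to five decimals, and the relative gap that remains.}
\label{tab:bounds}
\end{table}

Regular simplices do not tile $\R^d$ for $d\ge3$, and Theorem~\ref{thm:main} does not settle Gersho's conjecture. We also make no claim about the Conway--Sloane bound for $d\ge9$.

\subsubsection{Integration by parts along Voronoi faces}

In Section~\ref{sec:faces} we define an average $\av{\cdot}_j$ over the Voronoi faces of codimension $j$, each weighted by the volume of its dual Delaunay simplex. The divergence theorem relates consecutive averages. The coefficients in this relation have both signs, but each average is taken with respect to a positive measure, and we apply inequalities only under these measures. A first consequence holds in every dimension and explains the form of $Q_*$.

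\begin{theorem}\label{thm:formula}
Let $X$ be a periodic configuration that is generic in the sense of Section~\ref{sec:averages}, and let $\ell(\sigma)$ be half the mean squared edge length of a simplex $\sigma$. Then
\[
Q=\frac1{d+1}\sum_{j=1}^d\frac j{j+2}\av{\ell}_j
\qquad\text{and}\qquad
\av\ell_1\le\av\ell_2\le\dots\le\av\ell_d .
\]
\end{theorem}

\subsubsection{Calibration}

Both $Q$ and $n$ are averages over the Voronoi facets of functions of the squared distance $t$ to $X$. Theorem~\ref{thm:main} therefore reduces to an inequality $\av{f}_1\ge0$ for one explicit convex function $f(t)$. In Section~\ref{sec:model} we compute how $f$ is transported from facets to vertices when all Delaunay simplices are regular. In Section~\ref{sec:calibration} we use the resulting functions on an arbitrary configuration to obtain
\[
\av f_1\ge\sum_{j=1}^d\av{D_j}_j ,
\]
and we prove that every $D_j$ is pointwise nonnegative. The only numerical input is a finite list of strict inequalities between explicit constants, checked in Appendix~\ref{app}.

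\section{Voronoi faces and Delaunay simplices}\label{sec:faces}

Throughout the paper we write
\[
k:=d-j,\qquad r_j:=\frac j{j+1},\qquad \tau:=r_d,\qquad t(x):=\dist(x,X)^2 .
\]
Note that $r_j$ is the squared circumradius of $\Delta_j$.

\subsection{Averages over dual pairs}\label{sec:averages}

We call $X$ \emph{generic} if, for every $x\in\R^d$, the points of $X$ nearest to $x$ are affinely independent. It suffices to prove Theorem~\ref{thm:main} for generic $X$. Indeed, replace $\Lambda$ by $m\Lambda$ with $m$ large. Then no two points on an empty sphere are congruent, and this persists under small periodic perturbations. Such points can thus be moved independently, so almost every small perturbation is generic. Finally, $G(X)$ is continuous under these perturbations.

Let $X$ be generic, and let $\mathcal S_j$ be the set of its Delaunay $j$-simplices modulo $\Lambda$. For $\sigma\in\mathcal S_j$, denote by $o_\sigma$ the circumcenter and by $R=R_\sigma$ the circumradius. The dual Voronoi face $F_\sigma$ is a convex $k$-dimensional polytope in the affine subspace through $o_\sigma$ orthogonal to $\sigma$. Its facets are the faces $F_{\sigma'}$ dual to the $(j+1)$-simplices $\sigma'\supset\sigma$, and
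\begin{equation}\label{eq:pyth}
t(x)=R_\sigma^2+|x-o_\sigma|^2\qquad\text{on }F_\sigma .
\end{equation}
For a translation-invariant function $\phi(t,\sigma)$, define
\[
\av\phi_j:=\frac1{\binom dj|\T|}\sum_{\sigma\in\mathcal S_j}|\sigma|\int_{F_\sigma}\phi(t(x),\sigma)\,dx ,
\]
where a point has volume one. The products $|\sigma||F_\sigma|$ and the normalization $\av1_j=1$ appear in \cite[Sect.~5]{EN20}.

If $\sigma$ has vertices $v_i$, let $\sigma_i$ be the facet opposite $v_i$, and let $\lambda_i$ be the barycentric coordinates of $o_\sigma$. We set
\[
P\phi(t,\sigma):=\sum_i\lambda_i\,\phi(t,\sigma_i).
\]
The $\lambda_i$ sum to one, but they may be negative. The next lemma sums the classical recursion for integrals over a polytope (cf.~\cite{CS82,Las98}) over the whole tessellation.

\begin{lemma}[Integration by parts]\label{lem:ibp}
Let $0\le j\le d-1$, and let $\phi(t,\sigma)$ be continuous and piecewise $C^1$ in $t\ge R_\sigma^2$. Then
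\[
\av{\phi+\tfrac2k(t-R^2)\,\partial_t\phi}_j=\av{P\phi}_{j+1}.
\]
Moreover,
\begin{equation}\label{eq:facet}
\av1_j=1\quad(0\le j\le d),\qquad \av t_1=\frac{d+2}d\,Q,\qquad \av{t^{-d/2}}_1=\omega_d\,n .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:pyth}, the vector field $\phi(t(x),\sigma)(x-o_\sigma)$ on $F_\sigma$ has divergence $k\phi+2(t-R^2)\partial_t\phi$.

Let $\sigma'$ be a Delaunay simplex obtained from $\sigma$ by adding a vertex $v$ at height $h$ above $\sigma$. Let $e$ be the unit vector parallel to $\sigma'$, orthogonal to $\sigma$ and pointing towards $v$. Then $e$ is the outer normal of $F_\sigma$ along $F_{\sigma'}$. On this facet,
\[
(x-o_\sigma)\cdot e=(o_{\sigma'}-o_\sigma)\cdot e=\lambda h,
\]
where $\lambda$ is the barycentric coordinate of $o_{\sigma'}$ at $v$. Apply the divergence theorem, multiply by $|\sigma|$ and sum over $\sigma$. The identity follows from $h|\sigma|=(j+1)|\sigma'|$ and $k\binom dj=(j+1)\binom d{j+1}$.

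The choices $\phi=1$, and $\phi=t$ with $j=0$, give the first two formulas in \eqref{eq:facet}. For the third, use the same boundary computation with $j=0$ and the field $(x-v)/|x-v|^d$. Its flux through the boundary of the cell of $v$ is $d\omega_d$.
\end{proof}

\subsection{Moments of a simplex}

Let $\sigma$ be a $j$-simplex with $j\ge1$. Put $\ell_{ii'}:=\frac12|v_i-v_{i'}|^2$, and let $\ell$ be the mean of these numbers over all edges. Let $w$ be the squared distance between the centroid and the circumcenter, so that $w=0$ for $j=1$. Averaging $|v_i-o_\sigma|^2$ over the vertices gives
\begin{equation}\label{eq:R}
R^2=r_j(1+z)+w,\qquad\text{where } z:=\ell-1 .
\end{equation}
At a point $y\in\sigma$ with barycentric coordinates $\alpha_i$, we have
\[
q(y):=R^2-|y-o_\sigma|^2=2\sum_{i<i'}\alpha_i\alpha_{i'}\ell_{ii'} .
\]
In particular, $q$ restricts on each facet to the corresponding function of that facet. Let $M_m(\sigma)$ be the mean of $q^m$ over $\sigma$; for a point, $M_1=M_2=0$. The divergence theorem for the field $q^m(y-o_\sigma)$ yields
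\begin{equation}\label{eq:PM}
PM_m=\Bigl(1+\frac{2m}j\Bigr)M_m-\frac{2m}j\,R^2M_{m-1},\qquad m\ge1 .
\end{equation}
The mean of $\prod_i\alpha_i^{n_i}$ over $\sigma$ is $j!\prod_i n_i!/(j+\sum_i n_i)!$. Hence
\[
M_1=\frac j{j+2}\,\ell,\qquad M_2(\Delta_j)=\frac{j(j^2+5j+2)}{(j+2)(j+3)(j+4)} .
\]
The quotient $Y:=M_2(\sigma)/M_2(\Delta_j)$ is a convex quadratic form in the variables $\ell_{ii'}$, invariant under permutations of the vertices. Averaging over these permutations shows that $I:=Y-\ell^2\ge0$. We measure the deviation of $\sigma$ from $\Delta_j$ by
\[
\Xi:=Y-2\ell+1=z^2+I\ge0 .
\]
For $j=1$ we have $I=0$.

\begin{lemma}\label{lem:simplex}
Let $\sigma$ be a $j$-simplex with $j\ge2$. Then
\begin{equation}\label{eq:Pz}
Pz=z-c_jw,\qquad c_j:=\frac{2(j+1)}{j(j-1)} .
\end{equation}
If in addition $R\le1$, then
\begin{equation}\label{eq:PXi}
P\Xi\ge\Xi-w(\delta_j+\gamma_jz),
\end{equation}
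where $\gamma_2:=\frac{25}4$, $\delta_2:=\frac78$ and
\[
\gamma_j:=\frac{4(j+1)(j+3)}{(j-1)(j^2+3j-2)},\qquad \delta_j:=\frac{2\gamma_j}{j(j+3)}\qquad(j\ge3).
\]
\end{lemma}

\begin{proof}
For $m=1$, \eqref{eq:PM} reads $\frac{j-1}{j+1}P\ell=\ell-\frac2jR^2$. Together with \eqref{eq:R}, this gives \eqref{eq:Pz}.

For $m=2$, put $g:=4/\bigl((j+2)M_2(\Delta_{j-1})\bigr)$. Then \eqref{eq:PM} reads $PY=(1+gr_j)Y-g\ell R^2$, where the coefficient of $Y$ can be read off from the case $\sigma=\Delta_j$. Therefore
\[
P\Xi-\Xi=gr_jI-w\,(g-2c_j+gz).
\]
For $j\ge3$ we have $g=\gamma_j$ and $g-2c_j=\delta_j$, so \eqref{eq:PXi} follows from $I\ge0$.

For $j=2$ the right-hand side is $5I-w(\frac32+\frac{15}2z)$. If $\ell_1,\ell_2,\ell_3$ denote the three numbers $\ell_{ii'}$, then $Y=\frac16\sum_{i\le i'}\ell_i\ell_{i'}$, so $4I=\frac13\sum_i\ell_i^2-\ell^2$. Heron's formula becomes $16|\sigma|^2=12(\ell^2-8I)$. Since $16|\sigma|^2R^2=8\ell_1\ell_2\ell_3\le8\ell^3$, we obtain
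\[
(\ell^2-8I)R^2\le\tfrac23\ell^3=\ell^2(R^2-w).
\]
Thus $8I\ge8IR^2\ge\ell^2w\ge(1+2z)w$, which gives \eqref{eq:PXi}.
\end{proof}

\subsection{Exact representation of the error}

\begin{proof}[Proof of Theorem~\ref{thm:formula}]
Lemma~\ref{lem:ibp} and \eqref{eq:Pz} give $\av\ell_{j-1}=\av\ell_j-c_j\av w_j\le\av\ell_j$.

Put $t_j=\av t_j$ and $q_j=\av{M_1}_j$. Lemma~\ref{lem:ibp} and \eqref{eq:PM} give, for $0\le j\le d$,
\[
(k+2)t_j-kt_{j+1}=2\av{R^2}_j=(j+2)q_j-jq_{j-1},
\]
where terms with coefficient zero are omitted. Multiply by $k+1$ and sum over $j$. The left-hand side telescopes to $(d+1)(d+2)Q$, and the right-hand side becomes $(d+2)\sum_jq_j$.
\end{proof}

\section{Comparison functions from the regular simplex}\label{sec:model}

From now on, $3\le d\le8$.

\subsection{Distribution of the squared distance}

Let $V_1,\dots,V_{d-1}$ be independent random variables in $[0,1]$ with $\Pr(V_i\le v)=v^{(d-i)/2}$. For $0\le j\le d-1$ and $t>0$, set
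\[
\Pi_j:=V_1\cdots V_j,\qquad W_j:=\sum_{i=1}^j(\Pi_{i-1}-\Pi_i)\,r_i,\qquad T_j(t):=\Pi_jt+W_j ,
\]
with $\Pi_0=1$ and $W_0=0$. Thus $T_j(t)$ is a convex combination of $r_1,\dots,r_j$ and $t$.

\begin{lemma}\label{lem:model}
The variable $T:=T_{d-1}(\tau)$ satisfies
\[
\E T=\bar t:=\frac{d+2}d\,Q_*,\qquad \E T^{-d/2}=\omega_d\,n_* .
\]
\end{lemma}

\begin{proof}
We have $\E\Pi_j=\frac{k(k+1)}{d(d+1)}$, and hence
\[
\E T=\frac2{d(d+1)}\sum_{i=1}^d(d+1-i)\,r_i=\frac{d+2}{d(d+1)}\Bigl(d+3-2\sum_{i=1}^{d+2}\frac1i\Bigr)=\frac{d+2}d\,Q_* .
\]
The barycentric subdivision cuts $\Delta_d$ into $(d+1)!$ copies of the orthoscheme
\[
O=\{(s_1h_1,\dots,s_dh_d):1\ge s_1\ge\dots\ge s_d\ge0\},\qquad h_i^2=r_i-r_{i-1},
\]
and $d!$ of them meet at each vertex. Let $x$ be uniformly distributed on the facet $\{s_1=1\}$ of $O$. The variables $(s_{i+1}/s_i)^2$ are independent and have the laws of the $V_i$. So $|x|^2$ has the law of $\sum_i\Pi_{i-1}(r_i-r_{i-1})=T$.

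The flux of $x/|x|^d$ through this facet is therefore $d|O|\,\E T^{-d/2}$. It also equals the solid angle $d\omega_d\theta_d/d!$, which proves the second formula.
\end{proof}

We now define
\begin{equation}\label{eq:f}
f(t):=b\,t^{-d/2}+t-a,\qquad b:=\frac{2\bar t}{d\,\omega_dn_*},\qquad a:=\frac{d+2}d\,\bar t .
\end{equation}
By Lemma~\ref{lem:model}, $\E f(T)=0$ and $\E[Tf'(T)]=0$. By \eqref{eq:facet}, a generic configuration of density $n=n_*$ satisfies
\begin{equation}\label{eq:target}
\av f_1=\frac{d+2}d\,(Q-Q_*).
\end{equation}

\subsection{Differential relations and monotonicity}

For $0\le j\le d-1$, define smooth functions on $(0,\infty)$ by
\[
A_j(t):=\E f(T_j(t)),\qquad B_j(t):=\E\bigl[W_jf'(T_j(t))\bigr].
\]
Then $A_0=f$ and $B_0=0$, and the choice of $a$ and $b$ gives
\begin{equation}\label{eq:top}
A_{d-1}(\tau)=0,\qquad \tau A_{d-1}'(\tau)+B_{d-1}(\tau)=0 .
\end{equation}
We also set
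\[
\beta_j:=\tfrac2kB_j'\quad(1\le j\le d-1),\qquad K_j:=\tfrac2kA_j'-c_jB_{j-1}\quad(2\le j\le d-1).
\]

\begin{lemma}\label{lem:ode}
For $1\le j\le d-1$,
\begin{equation}\label{eq:ode}
A_{j-1}=A_j+\tfrac2k(t-r_j)A_j',\qquad
B_{j-1}=B_j+\tfrac2k\bigl((t-r_j)B_j'-r_jA_j'\bigr).
\end{equation}
The functions $-A_j'$, $-B_j$ and $\beta_j$ are decreasing and convex, and so is $K_j$ for $j\ge2$. Moreover, $\beta_j>0$ and $|\beta_j'|\le6\beta_j/t$.
\end{lemma}

\begin{proof}
The function $\Phi_j(t,\ell):=\E f(\Pi_jt+\ell W_j)$ satisfies
\[
\Phi_j(t,\ell)=\int_0^1\Phi_{j-1}\bigl(r_j\ell+v(t-r_j\ell),\ell\bigr)\,d(v^{k/2}).
\]
Integrating by parts in $v$ gives $\Phi_j+\frac2k(t-r_j\ell)\partial_t\Phi_j=\Phi_{j-1}$. This identity and its $\ell$-derivative at $\ell=1$ are \eqref{eq:ode}.

The assertions on $A_j$, $B_j$ and $\beta_j$ follow by differentiating under the expectation, since $f''>0$, $f'''<0$ and $f''''>0$. For the last one we use $\Pi_jt\le T_j(t)$ and $s|f'''(s)|=(\frac d2+2)f''(s)\le6f''(s)$.

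To treat $K_j$, let $Lh:=(k+2)h+2(t-r_j)h'$. Every smooth $h$ satisfies
\[
h(t)=\frac12\int_0^1v^{k/2}\,(Lh)\bigl(r_j+v(t-r_j)\bigr)\,dv,
\]
so it suffices to show that $LK_j$ is decreasing and convex. We use the derivative of the first equation in \eqref{eq:ode}, and the second equation with $j-1$ in place of $j$. With $\xi_j:=1-c_jr_{j-1}$, these give
\[
LK_j=2\xi_jA_{j-1}'-c_j\bigl((k+1)B_{j-2}+B_{j-1}\bigr)+2c_j(r_j-r_{j-1})B_{j-1}' .
\]
For $j=2$ we have $\xi_2=-\frac12$, and every term is nonincreasing and convex. For $j\ge3$ we have $\xi_j>0$, and we substitute $2A_{j-1}'=(k+1)(K_{j-1}+c_{j-1}B_{j-2})$. The coefficient of $-B_{j-2}$ becomes
\[
(k+1)(c_j-\xi_jc_{j-1})=\frac{2(k+1)}{(j-1)(j-2)}>0,
\]
and the claim follows by induction on $j$.
\end{proof}

\subsection{Conditions at the circumradius}

Fix $\eps:=\frac1{80}$. Set $\eps_j:=\eps$ for $1\le j\le d-2$, and $\eps_{d-1}:=0$. For $2\le j\le d-1$, define the functions
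\begin{equation}\label{eq:mu}
\chi_j:=\sqrt{\beta_j}-\sqrt{\eps\gamma_j},\qquad
\mu_j(t):=K_j(t)-\eps\delta_j-\chi_j(t)^2\,\frac{(t-r_j)_+}{r_j}.
\end{equation}
We also need the following constants, in which all functions are evaluated at $t=\tau$:
\begin{equation}\label{eq:constants}
\begin{gathered}
\eta_j:=1-\frac{r_j}\tau=\frac k{d(j+1)},\qquad p:=-\frac{\tau B_{d-1}'}{B_{d-1}}-1,\\
H_j:=\tau A_j'+B_j+pA_j,\qquad J_j:=\tau B_j'+(p+1)B_j+2\eps_j,\\
S_1:=\tfrac12\bigl(B_1'-(d-1)\eps\bigr),\qquad S_j:=r_jB_j'\quad(j\ge2).
\end{gathered}
\end{equation}
By \eqref{eq:top} and the choice of $p$, we have exactly $H_{d-1}=J_{d-1}=0$. The next lemma is verified in Appendix~\ref{app}.

\begin{lemma}\label{lem:numbers}
For $3\le d\le8$, the following inequalities hold at $t=\tau$:
\begin{enumerate}
\item[(i)] $A_1>0$, $A_1'>0$, $\beta_1>2\eps$, $B_{d-1}<0$ and $p>0$;
\item[(ii)] $\mu_j>0$, $\beta_j<\frac12$ and $K_j'<-2\eta_j$, for $2\le j\le d-1$;
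\item[(iii)] $0<\eta_jJ_j<(1-\eta_j)H_j$ and $J_j<H_j+S_j$, for $1\le j\le d-2$.
\end{enumerate}
\end{lemma}

Monotonicity extends the first inequality of (ii) to all smaller values of $t$.

\begin{lemma}\label{lem:mu}
For $2\le j\le d-1$, we have $\mu_j>0$ on $(0,\tau]$.
\end{lemma}

\begin{proof}
It suffices to show that $\mu_j$ is decreasing. On $(0,r_j]$ this follows from Lemma~\ref{lem:ode}. On $[r_j,\tau]$, put $y=t-r_j$. Since $|\chi_j'|\le3\sqrt{\beta_j}/t$,
\[
\mu_j'=K_j'-\frac{\chi_j^2+2y\chi_j\chi_j'}{r_j}\le K_j'+\frac{(y\chi_j')^2}{r_j}\le K_j'+\frac9{r_j}\,(t^6\beta_j)\Bigl(\frac y{t^4}\Bigr)^2 .
\]
The functions $K_j'$ and $t^6\beta_j$ are nondecreasing by Lemma~\ref{lem:ode}. So is $y/t^4$, because $t\le\frac89\le\frac43r_j$. We may therefore evaluate the last expression at $\tau$. Using (ii), $\eta_j\le\frac14$ and $r_j\ge\frac23$, we get
\[
\mu_j'\le K_j'(\tau)+\frac{9\beta_j(\tau)\eta_j^2}{r_j}\le-2\eta_j+\frac{27}{16}\eta_j<0 .\qedhere
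\]
\end{proof}

\section{Calibration of the quantization error}\label{sec:calibration}

\subsection{Test functions and defects}

For $0<t\le\tau$, we define $\Psi_0(t):=f(t)$ and, on $j$-simplices,
\[
\Psi_j(t,\sigma):=A_j(t)+B_j(t)\,z(\sigma)+\eps_j\,\Xi(\sigma),\qquad1\le j\le d-1 .
\]
The first two terms are the linearization at $\ell=1$ of the function $\Phi_j(t,\ell)$, which solves the transport problem exactly for regular simplices. The third term controls flat simplices, whose circumradius is large compared with their edges. We extend these functions continuously to $t>\tau$ by homogeneity:
\[
\Psi_j(t,\sigma):=(\tau/t)^p\,\Psi_j\bigl(\tau,\sqrt{\tau/t}\,\sigma\bigr),\qquad0\le j\le d-1 .
\]
The \emph{defects} are
\[
D_j:=P\Psi_{j-1}-\Psi_j-\tfrac2k(t-R^2)\,\partial_t\Psi_j\quad(1\le j\le d-1),\qquad D_d:=P\Psi_{d-1},
\]
where we use the left derivative at $t=\tau$.

\begin{proposition}\label{prop:defect}
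Let $\sigma$ be any nondegenerate $j$-simplex. If $1\le j\le d-1$, then $D_j(t,\sigma)\ge0$ for all $t\ge R^2$. If $j=d$, then $D_d(R^2,\sigma)\ge0$.
\end{proposition}

\subsection{Positivity of the defects}

\paragraph{Step 1: the case $j\le d-1$ and $t\le\tau$.}
By \eqref{eq:R}, $t-R^2=(t-r_j)-r_jz-w$. Hence \eqref{eq:ode} gives
\[
\Psi_j+\tfrac2k(t-R^2)\partial_t\Psi_j=A_{j-1}+B_{j-1}z-r_j\beta_jz^2-w\bigl(\tfrac2kA_j'+\beta_jz\bigr)+\eps_j\Xi .
\]
For $j=1$ we have $w=0$ and $\Xi=z^2$, so that
\[
D_1=\underline D_1:=\bigl(\tfrac12\beta_1-\eps\bigr)z^2 .
\]
This is nonnegative, since $\beta_1(t)\ge\beta_1(\tau)>2\eps$.

For $j\ge2$ we apply Lemma~\ref{lem:simplex}, noting that $R^2\le\tau<1$, $\Xi\ge0$ and $\eps_j\le\eps_{j-1}=\eps$:
\begin{align*}
D_j&=r_j\beta_jz^2+w(K_j+\beta_jz)+\eps P\Xi-\eps_j\Xi\\
&\ge\underline D_j:=r_j\beta_jz^2+w\bigl(K_j-\eps\delta_j+(\beta_j-\eps\gamma_j)z\bigr).
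\end{align*}
Since $R^2-r_j=r_jz+w$ and $\chi_j(2\sqrt{\beta_j}-\chi_j)=\beta_j-\eps\gamma_j$, we can complete the square:
\[
\underline D_j=\frac1{r_j}\Bigl(r_j\sqrt{\beta_j}\,z+\chi_jw\Bigr)^2+w\Bigl(K_j-\eps\delta_j-\chi_j^2\,\frac{R^2-r_j}{r_j}\Bigr)\ge w\,\mu_j(t).
\]
This is nonnegative by Lemma~\ref{lem:mu}. Note that the argument proves $\underline D_j\ge0$ for all real $z$ and $w\ge0$ with $r_j(1+z)+w\le t$, whether or not they come from a simplex.

\paragraph{Step 2: the case $j=d$ and $t=R^2\le\tau$.}
Write $A=A_{d-1}$ and $B=B_{d-1}$. By \eqref{eq:R}, $z-c_dw\le t/\tau-1\le0$. Also $B(t)\le B(\tau)<0$. Using \eqref{eq:Pz}, \eqref{eq:top} and the convexity of $A$, we find
\[
D_d=A(t)+B(t)(z-c_dw)\ge A(t)+B(\tau)\Bigl(\frac t\tau-1\Bigr)=A(t)-A(\tau)-A'(\tau)(t-\tau)\ge0 .
\]

\paragraph{Step 3: rescaling for $t>\tau$.}
Put $\tilde\sigma=\sqrt{\tau/t}\,\sigma$. In this step and the next, $R$, $z$, $w$ and $\Xi$ refer to $\tilde\sigma$, so that $R^2\le\tau$. The operator $P$ commutes with dilations. Hence $D_d(t,\sigma)=(\tau/t)^pD_d(\tau,\tilde\sigma)\ge0$ by Step~2.

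Let $j\le d-1$. The quantities $\ell$ and $Y$ have degrees one and two in the squared edge lengths, and $Y-\ell=\Xi+z$. Therefore
\[
t\,\partial_t\Psi_j(t,\sigma)=-(\tau/t)^p\bigl[p\,\Psi_j(\tau,\tilde\sigma)+B_j(\tau)(1+z)+2\eps_j(\Xi+z)\bigr].
\]
Comparing with the left derivative $A_j'(\tau)+B_j'(\tau)z$, we obtain
\begin{equation}\label{eq:scaled}
(t/\tau)^pD_j(t,\sigma)=D_j(\tau,\tilde\sigma)+\frac2k\Bigl(1-\frac{R^2}\tau\Bigr)\bigl[H_j+J_jz+(p+2)\eps_j\Xi\bigr].
\end{equation}
For $j=d-1$ the square bracket vanishes, and Step~1 applies.

\paragraph{Step 4: the case $j\le d-2$ and $t>\tau$.}
The right-hand side of \eqref{eq:scaled} is at least
\[
\underline D_j\big|_{t=\tau}+\frac2k\Bigl(1-\frac{r_j(1+z)+w}\tau\Bigr)(H_j+J_jz).
\]
For $j\ge2$ and fixed $z$, this is an affine function of $w\in[0,\tau-r_j(1+z)]$. It is nonnegative at the right endpoint by Step~1. It remains to consider $w=0$, which is also the only case for $j=1$. There the expression equals $\frac2k$ times
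\[
S_jz^2+\bigl(\eta_j-(1-\eta_j)z\bigr)(H_j+J_jz),
\]
where $z\ge-1$ and $\eta_j-(1-\eta_j)z\ge0$. If $z\ge0$, both terms are nonnegative by Lemma~\ref{lem:numbers}. If $z=-\zeta$ with $0\le\zeta\le1$, we expand and use (iii):
\[
\eta_jH_j+\bigl((1-\eta_j)H_j-\eta_jJ_j\bigr)\zeta+\bigl(S_j-(1-\eta_j)J_j\bigr)\zeta^2\ \ge\ (H_j+S_j-J_j)\,\zeta^2\ \ge\ 0 .
\]
The first inequality holds because the first two coefficients are positive and $1\ge\zeta\ge\zeta^2$. This proves Proposition~\ref{prop:defect}. \qed

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $X$ is generic and, by scale invariance, that $n=n_*$.

By \eqref{eq:ode} and Lemma~\ref{lem:numbers}(i), $f(\tau)=A_0(\tau)>0$. Moreover $f'(\tau)\ge0$, because $f'$ is increasing, $T\le\tau$ and $\E[Tf'(T)]=0$. Hence $f(t)\ge f(\tau)\ge\Psi_0(t)$ for $t\ge\tau$, and so $f\ge\Psi_0$ everywhere.

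Lemma~\ref{lem:ibp} gives $\av{D_j}_j=\av{P\Psi_{j-1}}_j-\av{P\Psi_j}_{j+1}$ for $1\le j\le d-1$, and $P\Psi_0=\Psi_0$. We sum over $j$ and use \eqref{eq:target} and Proposition~\ref{prop:defect}:
\[
\frac{d+2}d\,(Q-Q_*)=\av f_1\ \ge\ \av{\Psi_0}_1=\sum_{j=1}^d\av{D_j}_j\ \ge\ 0 .
\]
Thus $G(X)\ge G_d^{\CS}$.

Finally, given $x_1,\dots,x_N$, apply this to $X=\{x_1,\dots,x_N\}+\Z^d$. Its density is at most $N$, and its error is at most $\int_{[0,1]^d}\min_i|x-x_i|^2\,dx$. This proves the bound for the cube, and letting $N\to\infty$ gives $G_d\ge G_d^{\CS}$.
\end{proof}

\appendix

\section{Calculations for the regular simplex}\label{app}

We verify Lemma~\ref{lem:numbers}. All the constants come from a linear recursion with rational coefficients, so no numerical integration is needed.

\subsection{Taylor coefficients}

Expand the function $u_j(t):=\E\,(T_j(t)/\tau)^{-d/2}$ at $\tau$ as $\sum_mu_{j,m}(1-t/\tau)^m$. Then
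\[
u_{0,m}=\binom{m+d/2-1}m,\qquad u_{j,m}=u_{0,m}\,\E\bigl[\Pi_j^m\,(T_j(\tau)/\tau)^{-d/2-m}\bigr].
\]
The functions $u_j$ satisfy the first equation in \eqref{eq:ode}, by the same proof. Comparing coefficients gives
\begin{equation}\label{eq:rec}
u_{j,m}=\frac{k\,u_{j-1,m}+2\eta_j(m+1)\,u_{j,m+1}}{k+2m}.
\end{equation}
Since $\Pi_j\tau\le T_j(\tau)$, we have $0\le(m+1)u_{j,m+1}\le(m+\frac d2)u_{j,m}$. Inserting this in \eqref{eq:rec} yields
\begin{equation}\label{eq:enclose}
\frac{k\,u_{j-1,m}}{k+2m}\le u_{j,m}\le\frac{k\,u_{j-1,m}}{k+2m-\eta_j(2m+d)} .
\end{equation}
For $j=1,\dots,d-1$ in turn, start from \eqref{eq:enclose} at some index $m$ and run \eqref{eq:rec} downwards. All coefficients are positive, so this produces rational lower and upper bounds. They converge geometrically, since the coefficient of $u_{j,m+1}$ is less than $\frac12$. Starting at $m=20$ is enough for the accuracy of Table~\ref{tab:values}.

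\subsection{Values of the constants}

Put $\hat b:=b\tau^{-d/2}=2\bar t/(d\,u_{d-1,0})$. Using the identity $tA_j'+B_j=\E[T_jf'(T_j)]$, we find at $t=\tau$
\begin{gather*}
A_j=\hat b\,u_{j,0}+\tau\,\E\Pi_j+\E W_j-a,\qquad
A_j'=\E\Pi_j-\frac{\hat b}\tau\,u_{j,1},\qquad
A_j''=\frac{2\hat b}{\tau^2}\,u_{j,2},\\
B_j=\E W_j+\hat b\Bigl(u_{j,1}-\frac d2\,u_{j,0}\Bigr),\qquad
B_j'=\frac{\hat b}\tau\Bigl(\frac{d+2}2\,u_{j,1}-2u_{j,2}\Bigr),
\end{gather*}
where
\[
\E\Pi_j=\frac{k(k+1)}{d(d+1)},\qquad \E W_j=\frac2{d(d+1)}\sum_{i=1}^j(d+1-i)\,r_i .
\]
The remaining quantities are given by \eqref{eq:mu}, \eqref{eq:constants} and $K_j'=\frac2kA_j''-c_jB_{j-1}'$. Table~\ref{tab:values} lists the results, computed with six or more decimals and then rounded. For $d=3,\dots,8$, the exponent $p$ is respectively
\[
6.66,\quad9.62,\quad12.82,\quad16.27,\quad19.93,\quad23.80 .
\]

\begin{table}[ht]
\centering\small
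$\begin{array}{cc|c|rrrr|cc|cc}
d&j&u_{j,0}&A_j&A_j'&B_j&B_j'&\mu_j&-K_j'&H_j&J_j\\\hline
3&1&1.34847&.00448&.11253&-.02167&.31174&&&.093&.093\\
&2&1.43228&0&.02688&-.02016&.20593&.0914&.552&0&0\\\hline
4&1&1.44538&.00954&.17702&-.01069&.34849&&&.223&.190\\
&2&1.61451&.00166&.05906&-.02057&.36940&.0586&.604&.043&.102\\
&3&1.65841&0&.01661&-.01329&.17634&.0458&.308&0&0\\\hline
5&1&1.51657&.01419&.23483&-.00172&.36256&&&.376&.303\\
&2&1.76072&.00376&.09385&-.01373&.48350&.0360&.617&.113&.238\\
&3&1.85858&.00073&.03637&-.01658&.36160&.0320&.391&.023&.097\\
&4&1.88524&0&.01097&-.00914&.15165&.0275&.197&0&0\\\hline
6&1&1.57115&.01823&.28590&.00501&.36522&&&.547&.424\\
&2&1.87943&.00591&.12936&-.00526&.56056&.0209&.613&.202&.415\\
&3&2.03118&.00176&.05809&-.01336&.51994&.0193&.444&.065&.240\\
&4&2.09430&.00036&.02451&-.01303&.33730&.0208&.274&.014&.089\\
&5&2.11206&0&.00766&-.00656&.13220&.0180&.138&0&0\\\hline
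7&1&1.61438&.02167&.33097&.00994&.36181&&&.731&.550\\
&2&1.97741&.00798&.16432&.00279&.61155&.0105&.601&.306&.619\\
&3&2.17969&.00290&.08122&-.00718&.64683&.0093&.475&.122&.441\\
&4&2.28223&.00093&.03945&-.01194&.51601&.0128&.333&.041&.227\\
&5&2.32604&.00020&.01751&-.01028&.31044&.0146&.203&.009&.081\\
&6&2.33866&0&.00558&-.00488&.11682&.0126&.102&0&0\\\hline
8&1&1.64951&.02457&.37088&.01352&.35513&&&.928&.676\\
&2&2.05955&.00990&.19802&.00980&.64431&.0032&.585&.421&.841\\
&3&2.30813&.00406&.10521&-.00006&.74566&.0018&.494&.190&.686\\
&4&2.45000&.00159&.05558&-.00780&.67427&.0056&.376&.079&.431\\
&5&2.52353&.00053&.02848&-.01035&.49610&.0094&.258&.028&.209\\
&6&2.55558&.00012&.01305&-.00822&.28513&.0108&.157&.006&.075\\
&7&2.56499&0&.00421&-.00374&.10447&.0092&.079&0&0
\end{array}$
\caption{Values at $t=\tau$, each to within one unit in the last displayed digit. The zeros are exact.}
\label{tab:values}
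\end{table}

Every inequality of Lemma~\ref{lem:numbers} follows from the table, even when each entry is moved by one unit in its last digit. The most delicate cases occur for $d=8$, where
\[
\mu_2=0.02544-0.02221>0,\qquad \mu_3=0.02902-0.02718>0,\qquad H_2+S_2-J_2=0.851-0.841>0
\]
to the displayed accuracy.

By Lemma~\ref{lem:model}, $u_{d-1,0}=\omega_dn_*\tau^{d/2}$ is the Coxeter--Few--Rogers constant, and it determines the values of $G_d^{\CS}$ in Table~\ref{tab:bounds}. This also gives an independent check of the recursion. For $d=3$ and $d=4$, the constant has the closed forms
\[
\frac{3\sqrt3}2\Bigl(3\arccos\frac13-\pi\Bigr)=1.43228\ldots,\qquad
\frac{96\pi}{25\sqrt5}\Bigl(5\arccos\frac14-2\pi\Bigr)=1.65841\ldots,
\]
in agreement with the table.

\end{document}
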